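\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathcal D}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imp}{Imp}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Local connectivity at almost every point]{Local connectivity of polynomial Julia sets at almost every point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected polynomial Julia set is either an indecomposable continuum or locally connected at almost every point, and that the first alternative requires a critical orbit which is dense in the Julia set. Siegel and Cremer points of any rotation number are allowed.
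\end{abstract}

\maketitle

\section{Statement of results}

Let $f$ be a monic complex polynomial of degree $d\ge2$ whose filled Julia set $K$ is connected, and let $J=\partial K$. Let $\Phi:\{|z|>1\}\to\C\setminus K$ be a conformal map with $f(\Phi(z))=\Phi(z^d)$. The \emph{external ray} of angle $\theta\in\R/\Z$ is the curve $r\mapsto\Phi(re^{2\pi i\theta})$. If $I\subset\R/\Z$ is a point or a closed arc, its \emph{impression} $\Imp(I)$ is the set of limits of sequences $\Phi(r_ne^{2\pi i\theta_n})$ with $r_n\to1$ and $\dist(\theta_n,I)\to0$. It is a subcontinuum of $J$, and $f(\Imp(I))=\Imp(dI)$.

Almost every ray lands, and the landing points are distributed according to the \emph{harmonic measure} $\omega$. This measure is invariant, ergodic and non-atomic, its support is $J$, and $\omega(f(E))=d\,\omega(E)$ whenever $f$ is injective on $E$. Its Lyapunov exponent is $\log d$.

The set $J$ is \emph{locally connected at} $x$ if $x$ has arbitrarily small connected neighbourhoods in $J$. These need not be open, so this property is also called connectedness im kleinen. We say that $J$ is \emph{locally connected almost everywhere} if it is locally connected at $\omega$-a.e.\ point and, in addition, $\Imp(\theta)$ is a single point for Lebesgue-a.e.\ $\theta$.

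Many Julia sets fail to be locally connected, among them all those which contain a Cremer point. Since $\omega$ has a positive exponent, one may hope that the failure is confined to a null set. Our main result says that this is so as soon as $f$ is well behaved near a single point of $J$.

\begin{theorem}\label{main}
If $J$ contains a backward stable point, then $J$ is locally connected almost everywhere. This applies in particular if no critical orbit is dense in $J$.
\end{theorem}

Here a point is \emph{backward stable} if it has a neighbourhood $W$ such that the largest diameter of a component of $f^{-n}(W)$ tends to zero as $n\to\infty$. By a classical argument of Fatou, every point of $J$ outside the closure of the critical orbits is backward stable. A closed forward invariant proper subset of $J$ is nowhere dense in $J$, so such points exist unless some critical orbit is dense in $J$.

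A continuum is \emph{indecomposable} if it is not the union of two proper subcontinua. Equivalently, every proper subcontinuum is nowhere dense in it. An indecomposable continuum is therefore locally connected at no point. Theorem~\ref{main} implies that nothing lies between the two extremes.

\begin{theorem}\label{dichotomy}
For every polynomial with connected Julia set, exactly one of the following holds:
\begin{enumerate}
\item[(a)] $J$ is locally connected almost everywhere;
\item[(b)] $J$ is indecomposable and every impression equals $J$.
\end{enumerate}
In case {\rm(b)}, $f$ has a Siegel or Cremer fixed point and a critical point whose orbit is dense in $J$.
\end{theorem}

Thus property (a), although defined in terms of a measure, depends only on the homeomorphism type of $J$.

These results address two questions. The first is whether a polynomial Julia set can be indecomposable. It was studied by Mayer and Rogers \cite{MR} and by Childers, Mayer and Rogers \cite{CMR}, who characterised indecomposability in terms of impressions. The second comes from the work of Blokh and Oversteegen \cite{BO1,BO2} on Cremer polynomials without biaccessible repelling or parabolic periodic points. They showed that such a Julia set is either \emph{solar}, with typical impressions degenerate, or a \emph{red dwarf}, which is locally connected nowhere and has a point common to all impressions. They left open whether red dwarfs exist.

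Solar quadratic examples were constructed in \cite{BBCO}, and the critical orbit of every neutral quadratic polynomial has since been controlled in \cite{DL}. Both works rest on renormalisation estimates for quadratic maps. Results based on puzzles, such as \cite{KvS} or the local connectivity on hyperbolic sets in \cite{LP}, exclude irrationally neutral cycles. We know of no earlier result which rules out red dwarfs or indecomposability in every degree under a hypothesis as weak as that of Theorem~\ref{main}. Theorem~\ref{dichotomy} shows, with no hypothesis, that a decomposable red dwarf does not exist.

A related idea appears in Bruin and Luzzatto \cite{BL}. For interval maps they read off the sign of a Lyapunov exponent from a topological property, namely that typical orbits reach a fixed scale along branches free of critical points. The Koebe principle turns this property into expansion. Bruin and Todd \cite{BT} transferred the idea to polynomials, assuming local connectivity in order to have a partition. We argue without a partition, in two steps. First, a topological construction produces many univalent branches over a continuum in $K$. This forces a measure of positive exponent on a set whose points are joined by small continua, and external rays land at typical points of that measure. Second, one such continuum with two rays cuts off a \emph{connected} piece of $J$, which $\omega$-typical orbits reach univalently.

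We have not been able to exclude case (b). Both questions above therefore remain open here for polynomials without any backward stable point in $J$.

\begin{conjecture}
Case {\rm(b)} of Theorem~\ref{dichotomy} does not occur.
\end{conjecture}

\section{Proof of Theorem \ref{main}}

We use the standard theory in \cite{Mil} and the following three facts.

\begin{enumerate}
\item[(F1)] If a domain $U$ meets $J$ and $E\subset U$ is compact, then $\diam\phi(E)\to0$ as $n\to\infty$, uniformly over all univalent branches $\phi$ of $f^{-n}$ on $U$. See the Shrinking Lemma in \cite{LM}.
\item[(F2)] If $\mu$ is an ergodic invariant probability measure on $J$ with positive Lyapunov exponent, then $\mu$-a.e.\ point is the landing point of an external ray \cite{Prz}.
\item[(F3)] Let $Y$ be a non-degenerate indecomposable plane continuum. The \emph{composant} of a point is the union of the proper subcontinua containing it. The composants partition $Y$. Each is dense, meagre, and the union of an increasing sequence of proper subcontinua \cite{Nad}. A composant is \emph{internal} if every plane continuum which meets it and is not contained in $Y$ meets all composants of $Y$. The union of the internal composants is residual in $Y$ \cite{Kra}.
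\end{enumerate}

A point is \emph{postcritical} if it equals $f^n(c)$ for a critical point $c$ and some $n\ge1$. We fix a large round disc $\D\supset K$ with $f^{-1}(\overline\D)\subset\D$.

A continuum is \emph{full} if its complement is connected. We write $\hat C$ for the union of a continuum $C$ with its bounded complementary components. If $C\subset K$, then $\hat C\subset K$ and $\hat C\cap J=C\cap J$, by the maximum principle.

Every component of $f^{-n}(C)$ is mapped onto $C$. Suppose that $C$ is full, and let $U\supset C$ be a Jordan domain such that $\overline U\setminus C$ contains no critical value of $f^n$. Each component $U'$ of $f^{-n}(U)$ is then a Jordan domain containing exactly one component $C'$ of $f^{-n}(C)$. This component is full, and $f^n:U'\setminus C'\to U\setminus C$ is a covering of annuli. Its degree, which we call the degree of $C'$, is one more than the number of critical points of $f^n$ in $C'$, counted with multiplicity.

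\medskip

We shall pull back inside subsystems of the following kind. Let $A_0\subset K$ be a full continuum which contains a critical point and satisfies $f(A_0)\subset A_0$. Let $A_n$ be the component of $f^{-n}(A_0)$ containing $A_0$. These sets increase, and we put
\[
T=\bigcup_{n\ge0}A_n .
\]
Choose $n_0$ such that $A:=A_{n_0}$ contains all critical points in $T$, and let $k-1\ge1$ be their number, counted with multiplicity. For $m\ge n_0$ the map $f:A_{m+1}\to A_m$ has degree $k$. So a point of $A_m$ has $k$ preimages in $T$, counted with multiplicity, and they all lie in $A_{m+1}$.

Let $C$ be a full continuum contained in some $A_m$. A \emph{lift} of $C$ of order $n$ is a component of $f^{-n}(C)$ which meets $T$. It is again contained in one of the sets $A_j$, and the degrees of the lifts of order $n$ add up to $k^n$. The simplest example is $A_0=K$, for which $T=K$ and $k=d$.

The counting in the first lemma goes back to Lyubich \cite{Lyu} and to Freire, Lopes and Ma\~n\'e \cite{FLM}.

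\begin{lemma}\label{branches}
Let $C\subset A_m$ be a full continuum meeting $J$. Suppose that for some critical point $c\in T$ we have $f^n(c)\notin C$ for infinitely many $n$. Then there are a lift $C'$ of $C$, a Jordan domain $U\supset C'$ and $\kappa>0$ such that, for every $n$, at least $\kappa k^n$ univalent branches $\phi$ of $f^{-n}$ on $U$ satisfy $\phi(C')\subset T$. The diameters of the lifts $\phi(C')$ tend to zero uniformly as $n\to\infty$.
\end{lemma}

\begin{proof}
The number of lifts of order $n$ is non-decreasing in $n$. Suppose that it is bounded. Then each lift of large order $n$ has a single lift of order one. The latter has degree $k$, so it contains every critical point in $T$. Hence $f^{n+1}(c)\in C$ for all large $n$, contrary to our assumption.

So there are $N=2d-1$ distinct lifts $C_1,\dots,C_N$ of the same order. Take disjoint Jordan domains $U_i\supset C_i$. Let $s_n(i)$ be the number of univalent branches $\phi$ of $f^{-n}$ on $U_i$ with $\phi(C_i)\subset T$, and let $s_n=\sum_is_n(i)$. The $s_n$ domains $\phi(U_i)$ are disjoint, so at most $d-1$ of them contain a critical value. Each of the others yields $k$ branches of the next order. Therefore
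\[
s_{n+1}-s_*\ge k(s_n-s_*),\qquad\text{where } s_*=\frac{k(d-1)}{k-1}\le 2d-2,
\]
and $s_n\ge k^n$. Each ratio $s_n(i)/k^n$ is non-increasing in $n$, so one of them is at least $1/N$ for all $n$. The last assertion is (F1).
\end{proof}

A \emph{bridge} is a continuum in $K$ on which two distinct external rays land. Every component of the preimage of a bridge is a bridge. The next statement is close in spirit to the dichotomy in \cite{BO1,BO2}.

\begin{proposition}\label{bridge}
Suppose that there are a bridge $C$ and a critical point $c$ such that $f^n(c)\notin\hat C$ for infinitely many $n$. Then $J$ is locally connected almost everywhere.
\end{proposition}

\begin{proof}
The two rays cut $\C\setminus\hat C$ into two unbounded domains $G_1$ and $G_2$. Let $I_i$ be a non-degenerate closed arc of angles whose rays lie in $G_i$, and let $Q_i=\Imp(I_i)\subset G_i\cup\hat C$. Then $\hat Q_1$ misses $G_2$ and $\hat Q_2$ misses $G_1$, so $\hat Q_1\cap\hat Q_2\subset\hat C$. Hence one of them, say $\hat Q_1$, omits $f^n(c)$ for infinitely many $n$. Apply Lemma~\ref{branches} to $\hat Q_1$, with $T=K$, to obtain $C'$, $U$ and $\kappa$.

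Every lift of $\hat Q_1$ of order $m$ contains the landing point of a ray whose angle $\theta$ satisfies $d^m\theta\in I_1$. By connectedness, it contains the impression of an arc of length $d^{-m}|I_1|$. Let $I'$ be such an arc for $C'$.

For each $n$, the disjoint lifts $\phi(C')$ contain the impressions of a set of angles of measure at least $\kappa|I'|$. Their diameters tend to zero. So the set of angles with degenerate impression has measure at least $\kappa|I'|$. This set is invariant under $\theta\mapsto d\theta$, and by ergodicity it has full measure.

Next, $f^m(\Imp(I'))=J$ for large $m$. Since $f^m$ is a local homeomorphism of $J$ off a finite set, Baire's theorem shows that $\Imp(I')$ has non-empty interior $W$ in $J$. For each $n$, the union of the sets $\phi(W)$ has harmonic measure at least $\kappa\,\omega(W)>0$. The points which lie in infinitely many of these unions therefore form a set of positive measure. They have arbitrarily small connected neighbourhoods $\phi(\Imp(I'))$ in $J$. Local connectivity at a non-critical point $x$ is equivalent to local connectivity at $f(x)$, so ergodicity of $\omega$ finishes the proof.
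\end{proof}

To build a bridge we need landing points in prescribed places. They come from the next lemma, in which counting preimages forces a positive Lyapunov exponent. The separation argument is that of Misiurewicz and Przytycki \cite{MP}.

\begin{lemma}\label{entropy}
Let $g$ be an iterate of $f$, let $z\in J$ and let $\Lambda\subset J$ be compact. Suppose that $S_n\subset g^{-n}(z)$ are sets such that
\[
g(S_{n+1})\subset S_n,\qquad \liminf_{n\to\infty}\frac1n\log\#S_n>0,\qquad \max_{x\in S_n}\dist(x,\Lambda)\to0 .
\]
Then $\Lambda$ contains uncountably many landing points of external rays.
\end{lemma}

\begin{proof}
No critical point of $g$ in $J$ is periodic. So, given $\eps>0$, these points have a neighbourhood $V$ which every orbit segment of large length $n$ visits at most $\eps n$ times. Choose $\delta>0$ such that $g$ is injective on $B(x,2\delta)$ for all $x\in J\setminus V$.

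Fix $x\in S_n$, and consider the points $x'\in g^{-n}(z)$ with $|g^i(x')-g^i(x)|\le\delta$ for $0\le i<n$. The point $g^{i+1}(x')$ determines $g^i(x')$ unless $g^i(x)\in V$. So there are at most $(\deg g)^{\eps n}$ such points. If $\eps$ is small, it follows that $S_n$ has an $(n,\delta)$-separated subset whose cardinality grows exponentially.

By Misiurewicz's proof of the variational principle \cite[Section 4.5]{KH}, some weak limit of the averages along the corresponding orbit segments is a $g$-invariant measure of positive entropy. It is supported on $\Lambda$, because $g^i(S_n)\subset S_{n-i}$. Take an ergodic component of positive entropy. It is non-atomic, and its Lyapunov exponent is positive by Ruelle's inequality \cite{Rue}. Now apply (F2) to the polynomial $g$.
\end{proof}

The next lemma uses a geometric coding tree, as in \cite{Prz,PZ}, whose edges are continua in $K$ instead of paths.

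\begin{lemma}\label{tree}
Let $C\subset A_m$ be a full continuum disjoint from $A$. Suppose that $C$ contains a point $z\in J$ and two distinct points $z_0,z_1\in g^{-1}(z)$, where $g$ is an iterate of $f$. Then there are bridges of arbitrarily small diameter.
\end{lemma}

\begin{proof}
Since $f(A)\subset A$, all lifts of $C$ are disjoint from $A$. So they contain no critical points and have degree one.

We define points $z_w$ and lifts $C_w\ni z_w$ for finite words $w$ in the letters $0,1$, starting from $z$ and $C$ for the empty word. Given $C_w$ and a letter $a$, let $z_{wa}$ be the point of $C_w$ which $g^{|w|}$ maps to $z_a$. Let $C_{wa}$ be the component of $g^{-|w|-1}(C)$ containing $z_{wa}$. By induction,
\[
C_w\cap C_{wa}\ne\emptyset,\qquad g(z_{aw})=z_w,\qquad g(C_{aw})=C_w .
\]
Distinct words of equal length give distinct points. Indeed, if $z_{wa}=z_{w'b}$, then applying $g^{|w|}$ gives $a=b$. Also $C_w=C_{w'}$, and hence $z_w=z_{w'}$.

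Put $b_t=2\deg g+(10/9)^t$ and choose $L$ such that
\begin{equation}\label{sum}
\sum_{t>L}b_t\,(2/3)^{t-1}\le\tfrac12 .
\end{equation}
Take a Jordan domain $U$ with $C\subset U\subset\D$ such that $\overline U\setminus C$ contains no critical value of $g^L$. Let $U_w$ be the component of $g^{-|w|}(U)$ containing $C_w$. Call $w$ \emph{univalent} if $g^{|w|}$ is injective on $U_w$. All words of length at most $L$ are univalent. The domains $U_w$ of univalent words of equal length are disjoint.

Call a word $w=aw'$ of length $t>L$ \emph{forbidden} if either
\begin{itemize}
\item $w'$ is univalent and $w$ is not, or
\item $w$ is univalent and $\area U_w>(9/10)^t\area\D$.
\end{itemize}
In the first case $U_{w'}$ contains a critical value of $g$. So at most $b_t$ words of length $t$ are forbidden.

Call a finite or infinite word \emph{allowed} if no block of consecutive letters in it is forbidden. By induction on the length, finite allowed words are univalent. By the Koebe theorem there is $M$ such that
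\begin{equation}\label{decay}
\diam C_w\le M(9/10)^{|w|/2}\qquad\text{for all allowed }w .
\end{equation}
Let $p_n$ be the number of allowed words of length $n$. If adding a letter to an allowed word gives a word which is not allowed, then that word ends in a forbidden block. Hence
\[
p_{n+1}\ge2p_n-\sum_{L<t\le n+1}b_t\,p_{n+1-t}.
\]
By induction and \eqref{sum}, $p_{n+1}\ge\frac32p_n$ for all $n$. (This way of counting is standard in pattern avoidance.)

By \eqref{decay}, for every infinite allowed word $a$ the points $z_{a_1\dots a_n}$ converge to a point $x(a)$, uniformly in $a$. The points $x(a)$ form a compact set $\Lambda$. The sets $S_n=\{z_w: w\text{ allowed},\ |w|=n\}$ accumulate only on $\Lambda$, so Lemma~\ref{entropy} applies to them.

Thus uncountably many of the points $x(a)$ are landing points. For each $n$, we can find two distinct ones, $x(a)$ and $x(a')$, such that $a$ and $a'$ share their first $n$ letters. The closure of
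\[
\bigcup_{t\ge n}\bigl(C_{a_1\dots a_t}\cup C_{a'_1\dots a'_t}\bigr)
\]
is a bridge, and by \eqref{decay} its diameter tends to zero as $n\to\infty$.
\end{proof}

We now look for a suitable subsystem.

\begin{proposition}\label{continuum}
Suppose that $f$ has an irrationally neutral fixed point $\alpha$, that it has no attracting or parabolic cycle in $\C$, and that $J$ contains a backward stable point. Then there is a non-degenerate continuum $Y\subsetneq J$ with $f(Y)=Y$ and
\[
Y=\overline{\{f^n(c): n\ge1,\ c\in Y\text{ critical}\}} .
\]
\end{proposition}

For quadratic Cremer polynomials, a continuum which is the closure of the critical orbit was obtained by Childers \cite{Chi}. In higher degree the difficulty is to discard the critical points outside $Y$. We do this with a local form of Ma\~n\'e's argument \cite{Man}. The hypotheses of Proposition~\ref{continuum} are in force until the end of its proof.

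We first note that for every $\eps>0$ there is $r(\eps)>0$ such that
\begin{equation}\label{koebe}
\diam\phi(B(y,s/4))\le\eps
\end{equation}
whenever $y\in\overline\D$, $s\le r(\eps)$, $n\ge0$ and $\phi$ is a univalent branch of $f^{-n}$ on $B(y,s/3)$. Otherwise, by the Koebe theorem, a sequence of iterates would converge to a finite constant on some disc. This is impossible, since every bounded Fatou component is eventually mapped to a Siegel disc.

A \emph{chain} is a sequence $W_0,\dots,W_n$ of domains in which each $W_{i+1}$ is a component of $f^{-1}(W_i)$. It is \emph{univalent} if $f^n$ is injective on $W_n$, and it \emph{follows} a set $E$ if every $W_i$ meets $E$. A point $x$ is \emph{$E$-stable} if for every $\eps>0$ there is a disc centred at $x$ such that all members of all chains which start from this disc and follow $E$ have diameter at most $\eps$. Backward stable points are $E$-stable for every $E$. By \eqref{koebe}, so are the points of $\partial\D$.

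For an open set $N$, let $P_N$ be the closure of $\{f^n(c):n\ge1,\ c\in N\text{ critical}\}$.

\begin{lemma}\label{local}
Let $N\subset\D$ be an open set whose boundary points are non-critical and $N$-stable. Let $E\subset N$ be compact and let $x\in N\setminus P_N$. Then $x$ is $E$-stable. Moreover, all chains which start from a small enough disc centred at $x$ and follow $E$ are univalent.
\end{lemma}

\begin{proof}
Components of preimages of small sets are uniformly small, and $\partial N$ is compact. So we can choose, in this order, constants $\eta>\rho>\eps>0$, with $\eps$ as small as we like, such that:
\begin{enumerate}
\item[(i)] if $\diam S\le3\eta$, then a component of $f^{-1}(S)$ which meets $N$ contains no critical point outside $N$;
\item[(ii)] $\rho<\dist(E,\C\setminus N)$, and all members of chains which start from $B(y,\rho)$, $y\in\partial N$, and follow $N$ have diameter at most $\eta$;
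\item[(iii)] if $\diam S\le\eps$, then all components of $f^{-1}(S)$ have diameter less than $\rho$.
\end{enumerate}
Let $\Omega\subset N\setminus P_N$ be a disc centred at $x$ of radius at most $r(\eps)$. For $y\in\Omega$ put $s(y)=\dist(y,\partial\Omega)$ and
\[
D_y=B(y,s(y)/4),\qquad D_y^+=B(y,s(y)/3).
\]
If $y'\in D_y^+$, then $D_{y'}$ has radius at least $s(y)/6$, so it meets $D_y$.

We prove the following claim by induction on $n$, for all $y\in\Omega$ at once.

\smallskip
\emph{If $D_y=W_0,\dots,W_n$ is a chain with all $W_i\subset N$, then $W_n=\phi(D_y)$ for a univalent branch $\phi$ of $f^{-n}$ on $D_y^+$. In particular, $\diam W_n\le\eps$ by \eqref{koebe}.}
\smallskip

This is clear for $n=0$. Assume that it holds up to $n$.

First consider a chain $D_{y'}=W_0',\dots,W_n'$ which merely follows $N$. We show that $\diam W'_n\le\eta$. If all its members lie in $N$, this follows from the claim. Otherwise let $W_i'$ be the first member not contained in $N$. Then $i\ge1$ and $\diam W'_{i-1}\le\eps$. So $W_i'$ has diameter less than $\rho$ and meets $\partial N$, and (ii) applies.

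Now let $D_y=W_0,\dots,W_{n+1}$ be a chain in $N$, and let $\phi$ be the branch of $f^{-n}$ given by the claim. For $y'\in D^+_y$, the set $D_{y'}\cap D_y^+$ is connected and meets $D_y$. Its pull-backs along $\phi$ therefore lie in a chain which starts from $D_{y'}$ and whose $i$-th member meets $W_i$. This chain follows $N$, so $\dist(\phi(y'),W_n)\le\eta$. Hence $\diam\phi(D_y^+)\le3\eta$.

Consider the component of $f^{-1}(\phi(D_y^+))$ containing $W_{n+1}$. By (i) it contains no critical point outside $N$. It contains none in $N$ either, because $D_y^+\cap P_N=\emptyset$. This proves the claim.

Finally, let a chain start from $D_x$ and follow $E$. If $W_0,\dots,W_i\subset N$, then $\diam W_{i+1}<\rho$ by the claim and (iii), so $W_{i+1}\subset N$ by (ii). Thus the claim applies to the whole chain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{continuum}]
Let $Z=\{\alpha\}$ if $\alpha$ is a Cremer point, and $Z=\partial\Delta$ if $\alpha$ has a Siegel disc $\Delta$. Then $Z\subset J$ is a continuum and $f(Z)=Z$.

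Given a disc $W_0$ centred on $Z$, define an infinite chain as follows. In the Cremer case, let $W_n\ni\alpha$. In the Siegel case, choose $u\in W_0\cap\Delta$ and let $W_n$ contain the $n$-th preimage of $u$ in $\Delta$. Taking $u$ close to $\partial\Delta$, we can make this chain follow any given neighbourhood of $Z$.

The diameters of these $W_n$ do not tend to zero. In the Siegel case this holds because $f|_\Delta$ is conjugate to a rotation. In the Cremer case we would otherwise obtain conformal maps $f^j:W_{n+j}\to W_n$ with $W_{n+j}\Subset W_n$, and $\alpha$ would be repelling. In particular, no point of $Z$ is backward stable.

Call an open set $N\subset\D$ \emph{admissible} if its boundary points are non-critical and $N$-stable, $Z\cup P_N\subset N$, and $J\not\subset P_N$.

Admissible sets exist. The set of backward stable points is open and backward invariant, so it contains every critical point whose orbit is dense in $J$. Let $P$ be the closure of the orbits of the remaining critical points. Then $J\not\subset P$, so $P$ contains no point with dense orbit. Remove from $\D$ a small closed disc around each critical point with dense orbit. If these discs avoid $P$ and the other critical points, and consist of backward stable points, then the resulting set is admissible.

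Let $N$ be an admissible set containing as few critical points as possible. We have $Z\subset P_N$. Otherwise, by Lemma~\ref{local}, the chain described above would be univalent for a small disc around a point of $Z\setminus P_N$. By (F1), the corresponding chain of a smaller disc would then shrink.

Let $Y$ be the component of $P_N$ containing $Z$. Then $f(Y)\subset Y$. A critical orbit in the Fatou set ends up in a cycle of Siegel discs, so its closure is disjoint from $J$. Hence $Y\subset J$, and $Y\ne J$.

As $Y$ is a component of the compact set $P_N$, it has arbitrarily small open neighbourhoods $N'$ with $\partial N'\cap P_N=\emptyset$. Choose one with $\overline{N'}\subset N$ such that all critical points in $\overline{N'}$ belong to $Y$. Then $P_{N'}\subset Y$, and Lemma~\ref{local} with $E=\overline{N'}$ shows that $N'$ is admissible.

By minimality, all critical points in $N$ lie in $Y$. Thus $Y=P_N$, which is the required formula. It implies that $Y$ contains a critical point and that $f(Y)=Y$. Since no critical point in $J$ is fixed, $Y$ is not a single point.
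\end{proof}

From now on $Y$ is the continuum of Proposition~\ref{continuum}, and the sets $A_n$, $A$ and $T$ are built from $A_0=\hat Y$. Note that $f^n(A_n\cap J)=Y$ and $A_n\cap J=\partial A_n$. Since $Y$ has no isolated points,
\begin{equation}\label{dense}
\begin{gathered}
\text{every non-empty open subset of $Y$ contains infinitely many}\\
\text{points of the orbit of some critical point $c\in Y$.}
\end{gathered}
\end{equation}
So Lemma~\ref{branches} applies to every full continuum $C\subset A_m$ which meets $J$ and does not contain $Y$. Likewise, Proposition~\ref{bridge} applies to every bridge which does not contain $Y$.

\begin{lemma}\label{double}
Suppose that $Y$ is not a component of $f^{-1}(Y)$. Then there are integers $n_1,n_2\ge1$ and full continua $C_i\subset A_{n_i}$, $i=1,2$, neither containing $Y$, with the following property. Every point of $Y$ which is not postcritical has, for $i=1$ or $i=2$, two distinct preimages under $f^{n_i}$ in $C_i$.
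\end{lemma}

\begin{proof}
Suppose first that $Y$ is the union of two proper subcontinua $B_1$ and $B_2$. Each $B_i$ has interior in $Y$, so it contains a point $f^{n_i}(c_i)$ with $c_i\in Y$ critical. Let $C_i$ be the component of $f^{-n_i}(\hat B_i)$ containing $c_i$. Its degree is at least two. It does not contain $Y$, because $f^{n_i}(Y)=Y\not\subset\hat B_i$.

Now suppose that $Y$ is indecomposable. Let $e\ge1$ be the least number of preimages in $Y$ of a point of $Y$ which is not a critical value. Take a small disc $D$ around a point where this minimum is attained. We can number the branches $\psi_1,\dots,\psi_d$ of $f^{-1}$ on $D$ so that $\psi_i(D)\cap Y=\emptyset$ for $i>e$. By minimality, $\psi_i(D\cap Y)\subset Y$ for $i\le e$. Hence
\[
O:=Y\cap f^{-1}(D)=\bigcup_{i\le e}\psi_i(D\cap Y)
\]
is open in $f^{-1}(Y)$.

If a subcontinuum of $Y$ is mapped onto $Y$, then by Baire's theorem it has interior in $O$, so it equals $Y$. Therefore $f$ maps each composant into a composant.

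By (F3) we can choose $y\in D\cap Y$ such that $\psi_1(y),\dots,\psi_e(y)$ lie in internal composants and the composant $L$ of $y$ contains no critical value. Write $L$ as an increasing union of continua $L_t\ni y$. Let $S_{i,t}$ be the component of $f^{-1}(L_t)$ containing $\psi_i(y)$. It is a finite covering space of $L_t$. Put $S_i=\bigcup_tS_{i,t}$.

For $i\le e$ we have $S_i\subset Y$. Otherwise some $S_{i,t}$ would meet all composants of $Y$. All composants would then be mapped into $L$, contradicting $f(Y)=Y$.

It follows that $S=S_1\cup\dots\cup S_e$ lies in $Y$ and contains $e$ preimages of every point of $L$. In particular, $S\supset O\cap f^{-1}(L)$. For $i>e$ the set $S_i$ is disjoint from $S$, because $\psi_i(y)\notin Y$. So $\overline{S_i}$ is a continuum which misses $O$ and is mapped onto $Y$.

Since $f$ is open and $L$ is dense in $Y$,
\[
f^{-1}(Y)=Y\cup\bigcup_{i>e}\overline{S_i}.
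\]
As $Y$ is not a component of this set, one of the continua $Y'=\overline{S_i}$, $i>e$, meets $Y$. Every point of $L$ has two distinct preimages, one in $Y$ and one in $Y'$. By passing to limits, the same holds for every point of $Y$ which is not a critical value.

By \eqref{dense} there are $o\in O$ and $m\ge1$ with $f^m(o)\in O$. Since $f^m(Y')=Y$ meets $Y'$, some component $Y''$ of $f^{-m}(Y')$ meets $Y'$. The continuum $Y'\cup Y''$ lies in $A_{m+1}$ and does not contain $o$. Moreover $f^m(Y'\cup Y'')=Y\cup Y'$. So every point of $Y$ which is not a critical value has two distinct preimages under $f^{m+1}$ in $Y'\cup Y''$. Take $n_1=n_2=m+1$, and let $C_1=C_2$ be the filled continuum of $Y'\cup Y''$.
\end{proof}

\begin{proposition}\label{existence}
There is a bridge which does not contain $Y$.
\end{proposition}

\begin{proof}
We start with an observation.

\smallskip
$(*)$ \emph{If $z\in A\cap J$ and $f^{-n}(z)\cap T\subset A$ for all $n$, then $Y$ contains uncountably many landing points.}
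\smallskip

Indeed, an orbit in $J$ meets each critical point at most once, so the local degrees of the iterates of $f$ on $J$ are bounded. Hence $\#(f^{-n}(z)\cap T)$ is at least a constant times $k^n$. By Lemma~\ref{entropy}, $A\cap J$ contains uncountably many landing points, and so does its image $Y$ under $f^{n_0}$.

Suppose that $Y$ is a component of $f^{-1}(Y)$. The connected set $\partial A_1$ then equals $Y$, so $T=A_0$. By $(*)$, $Y$ is a bridge. Since $Y\ne J$, the set $f^{-1}(Y)$ has another component, and this is a bridge disjoint from $Y$.

We may therefore assume that Lemma~\ref{double} applies. If a ray lands at a point of $Y$ which is not postcritical, then $C_1$ or $C_2$ is the required bridge. So we also assume that $Y$ contains only countably many landing points. We shall construct a continuum as in Lemma~\ref{tree}.

\medskip
\emph{Step 1: accessible points.} Uncountably many points of $Y$ are accessible from $\C\setminus A_0$. Choose one, $y$, which is not postcritical. For each $j$ choose $y_j\in Y$ with $f^j(y_j)=y$. Then $y_j$ is not postcritical, and pulling back an access shows that $y_j$ is accessible from $\C\setminus A_j$. After renumbering, $C_1$ contains two preimages of $y_j$ under $f^{n_1}$ for infinitely many $j$.

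\medskip
\emph{Step 2: some lift of $C_1$ is disjoint from $A$.} Suppose not. By Lemma~\ref{branches} there are lifts $C^{(s)}$ of $C_1$ whose diameters tend to zero. Choose $z_s\in C^{(s)}\cap A$. We may assume that $z_s\to z\in A\cap J$.

Let $w\in f^{-m}(z)\cap T$, so that $w\in A_{n_0+m}$. There are points $w_s\to w$ with $f^m(w_s)=z_s$. They lie in $A_{n_0+m}$ for large $s$, because this set is open in $f^{-m}(A)$. The components of $f^{-m}(C^{(s)})$ containing $w_s$ are thus lifts of $C_1$. They meet $A$ and their diameters tend to zero, so $w\in A$. By $(*)$ this contradicts our assumption on landing points.

Let $C^*$ be a lift of $C_1$ disjoint from $A$, and let $n$ be $n_1$ plus its order. For infinitely many $j$, $C^*$ contains two distinct preimages of $y_j$ under $f^n$.

\medskip
\emph{Step 3: the part of $T$ behind $C^*$.} Choose $z\in C^*\cap J$. Since $z\notin A$, it has two distinct preimages $u_0,u_1\in T$. Fix $j\ge n_0$ as in Step 2, so large that $A_j$ contains $C^*$, $u_0$ and $u_1$.

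Take a Jordan domain $U\supset A_j$ such that $\overline U\setminus A_j$ contains no critical value of $f^n$. Let $U'$ be the component of $f^{-n}(U)$ containing $A_{n+j}$. Join $y_j$ to $\partial U$ by an arc $\gamma$ whose interior lies in $U\setminus A_j$. The preimages of $\gamma$ cut the annulus $U'\setminus A_{n+j}$ into sectors, each of which $f^n$ maps onto $U\setminus(A_j\cup\gamma)$.

Two of these preimage arcs, $\gamma'$ and $\gamma''$, end on $C^*$. The continuum $\Gamma=\gamma'\cup C^*\cup\gamma''$ joins two points of $\partial U'$. So at least two components of $U'\setminus\Gamma$ contain a sector. The set $A$ is connected and misses $\Gamma$. Hence one of these components, $G$, is disjoint from $A$. Put
\[
C=C^*\cup(A_{n+j}\cap G).
\]
This set is compact and disjoint from $A$. It is connected, because a closed and open subset of $C$ which misses $C^*$ is closed and open in $A_{n+j}$, and so is empty.

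Every point of $A_j\cap J$ is a limit of points of $U\setminus(A_j\cup\gamma)$. Lifting these points to a sector in $G$, we see that $f^n(C)\supset A_j\cap J$. In particular, $C$ contains points $z_0,z_1$ with $f^n(z_a)=u_a$. These are distinct preimages of $z\in C$ under $f^{n+1}$.

Finally, $\hat C\subset A_{n+j}$ is also disjoint from $A$, because $A$ is connected and meets $J$. By Lemma~\ref{tree} there is a bridge of diameter less than $\diam Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In each of three cases we verify the hypothesis of Proposition~\ref{bridge}.

Suppose that $f$ has an attracting or parabolic cycle in $\C$. Let $c$ be a critical point attracted to it, and let $V$ be a component of its immediate basin. Repelling periodic points accessible from $V$ are dense in $\partial V$ \cite{PZ}, and every repelling periodic point is a landing point \cite[\S18]{Mil}. Join two such points by an arc through $V$ which avoids the countable compact set $\overline{\{f^n(c):n\ge0\}}$. This arc is a suitable bridge.

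Suppose that all $d$ fixed points are repelling. Each is a landing point, and only $d-1$ rays are fixed. So two distinct rays land at some fixed point $\alpha$. Let $\alpha'\ne\alpha$ be a preimage of $\alpha$. Both $\{\alpha\}$ and $\{\alpha'\}$ are bridges, and any critical orbit is outside one of them infinitely often.

In the remaining case, $f$ has an irrationally neutral fixed point and no attracting or parabolic cycle in $\C$. Propositions~\ref{continuum} and~\ref{existence} give a bridge which does not contain $Y$, and it is suitable by \eqref{dense}.
\end{proof}

\section{Indecomposable Julia sets}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The two alternatives exclude each other. Suppose that (a) fails. The first two cases in the proof of Theorem~\ref{main} did not use backward stability, so $f$ has an irrationally neutral fixed point. By Theorem~\ref{main}, some critical point $c$ has an orbit which is dense in $J$.

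If a bridge $C$ does not contain $J$, then $f^n(c)\notin\hat C$ for infinitely many $n$. By Proposition~\ref{bridge}, every bridge therefore contains $J$.

Landing points are dense in $J$. So a subcontinuum with interior in $J$ is a bridge and equals $J$. Thus $J$ is indecomposable. The impression of a non-degenerate arc of angles is also a bridge, so it equals $J$. Since $\Imp(\theta)$ is the intersection of the impressions of the arcs centred at $\theta$, we get $\Imp(\theta)=J$ for every $\theta$.
\end{proof}

\subsection*{Example}

Let $f(z)=e^{2\pi i\theta}z+z^2$ with $\theta$ irrational. For generic $\theta$ the origin is a Cremer point and $J$ is not locally connected \cite{Mil}. Dudko and Lyubich \cite{DL} show that, for every irrational $\theta$, the critical orbit lies in a compact invariant set on which $f$ is injective. Since $f$ is not injective on $J$, this orbit is not dense in $J$. Combining their result, which is not used elsewhere in this paper, with Theorem~\ref{dichotomy}, we see that every connected quadratic Julia set is locally connected almost everywhere. The Cremer parameters show that ``almost everywhere'' cannot be replaced by ``everywhere'' in Theorem~\ref{main}.

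\end{document}
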